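# Brascamp–Lieb inequalities for Lipschitz maps, forward and reverse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brascamp–Lieb inequality of any simple datum survives when the linear maps are replaced by nonlinear maps that are close to them in Lipschitz norm. The inequality is global and its constant is asymptotically sharp. In particular, for simple data the nonlinear Brascamp–Lieb inequality holds for $C^1$ maps. The theorem covers all forward–reverse inequalities with simple data, including Barthe's reverse inequality. For arbitrary forward–reverse data with finite constant, we prove the sharp local nonlinear inequality for $C^{1,\alpha}$ maps.

## 1. Introduction

### 1.1 Setting

Let $I,J$ be disjoint nonempty finite sets. The letters $i,j,l$ range over $I$, $J$ and $I\cup J$ respectively. Fix Euclidean spaces $E_l$ of dimension $n_l\ge1$, and exponents $c_i,d_j>0$ with
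$$\sum_i c_in_i=\sum_j d_jn_j=:D.$$
Put $E=\bigoplus_iE_i$ and $n=\dim E$. A *box* is a product $\Omega=\prod\Omega_i$ of Borel sets. An example is $Q(z,r)=\{x:\max_i|x_i-z_i|\le r\}$.

Let $B=(B_j)$ be continuous maps $B_j:\Omega\to E_j$. A tuple of Borel functions $f_l:E_l\to[0,\infty)$ is *admissible* on $\Omega$ if
$$\prod_i f_i(x_i)^{c_i}\le\prod_j f_j(B_jx)^{d_j}\qquad(x\in\Omega).\tag{1.1}$$
Let $C(B,\Omega)$ be the least $C$ such that every integrable admissible tuple satisfies
$$\prod_i\Big(\int_{\Omega_i} f_i\Big)^{c_i}\le C\prod_j\Big(\int f_j\Big)^{d_j}.\tag{1.2}$$
The quotient of the two products in (1.2) is the *ratio* of the tuple.

For linear maps $L=(L_j)$, the number $\mathrm{BL}(L)=C(L,E)$ is the forward–reverse Brascamp–Lieb constant of [LCCV, CL]. In the *forward case*, where $|I|=1$ and $c=1$, (1.2) reads
$$\int_\Omega\prod_j f_j(B_jx)^{d_j}\,dx\le C\prod_j\Big(\int f_j\Big)^{d_j}.$$
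The case $|J|=1$ is Barthe's reverse inequality [Ba]. The reverse Young inequality and the inverse inequalities of [BW] also belong to this framework [CL].

A *product subspace* is a subspace $T=\bigoplus T_i$ with $T_i\subset E_i$. We call $L$ *simple* if
$$\sum_i c_i\dim T_i<\sum_j d_j\dim L_jT\quad\text{for all product subspaces }0\ne T\ne E .$$
By [CL], the non-strict inequalities characterise $\mathrm{BL}(L)<\infty$. So if $\gcd(n_l)=1$ and the exponents avoid finitely many hyperplanes, every datum with finite constant is simple.

### 1.2 Previous results

In the forward case, Bennett, Bez, Buschenhenke, Cowling and Flock [BBBCF] proved that
$$C(B,Q(x_0,r))\le(1+o(1))\,\mathrm{BL}(dB(x_0))\qquad(r\to0)$$
for $C^2$ maps. Simple data were treated earlier in [BBBF]. The method is an induction on scales in which errors are summed over all scales, so it needs a quantitative modulus of continuity for $dB$.

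At the scale-invariant regularity, $C^1$ or Lipschitz, the results I know of concern data of Loomis–Whitney or Finner type. They are due to Koch and Steinerberger [KS] and to Carbery, Hänninen and Valdimarsson [CHV]. Global inequalities are known for homogeneous maps [BBG], for algebraic maps [D1], and for bounded perturbations with bounded second derivatives [D2].

On the reverse side, Machado [Ma] proved a sharp local Brunn–Minkowski inequality in compact Lie groups. I know of no general nonlinear version of Barthe's inequality. Watanabe [W] recently began to extend the perturbative theory to forward–reverse data, by showing that every datum with finite constant is equivalent to data arbitrarily close to a geometric one.

### 1.3 New results

**Theorem A.** *Let $L$ be simple. For every $\delta>0$ there is $\varepsilon>0$ such that all maps $B_j:E\to E_j$ with $\max_j\mathrm{Lip}(B_j-L_j)\le\varepsilon$ satisfy*
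$$|C(B,E)-\mathrm{BL}(L)|\le\delta .$$

To my knowledge this is new already in the forward case. For general simple data, no finite bound was known even locally for $C^1$ maps.

**Theorem B.** *There is $\beta>0$, depending only on the dimensions and exponents, with the following property. Let $B$ be $C^1$ near $x_0$, with $\mathrm{BL}(dB(x_0))<\infty$. Suppose $dB$ has a nondecreasing modulus of continuity $\omega$ with $\int_0^1\omega(t)^\beta\,dt/t<\infty$. Then*
$$\lim_{r\to0}C(B,Q(x_0,r))=\mathrm{BL}(dB(x_0)).\tag{1.3}$$
*If $B$ is $C^{1,\alpha}$ with $0<\alpha\le1$, then $C(B,Q(x_0,r))\le(1+O(r^{\alpha\beta}))\,\mathrm{BL}(dB(x_0))$.*

Theorem B extends [BBBCF] to all forward–reverse data. Its proof also shows that the forward–reverse constant is locally Hölder continuous where it is finite.

**Corollary 1.** *If $B$ is $C^1$ near $x_0$ and $dB(x_0)$ is simple, then (1.3) holds.*

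Since Theorem A is scale invariant, it yields a discrete inequality with constant exactly one. Johnsrude [J] obtained such an inequality for integer polynomial maps on suitable congruence classes, by $p$-adic methods.

**Corollary 2.** *In the forward case, let $L$ be simple. There is $\varepsilon>0$ such that, whenever $\max_j\mathrm{Lip}(B_j-L_j)\le\varepsilon$, every finite set $A\subset E$ and all $f_j\ge0$ satisfy*
$$\sum_{x\in A}\prod_j f_j(B_jx)^{d_j}\le\prod_j\Big(\sum_{y\in B_j(A)}f_j(y)\Big)^{d_j}.$$
*In particular $\#A\le\prod_j(\#B_j(A))^{d_j}$.*

I do not prove Theorem A for non-simple data, and that case remains open. Loomis–Whitney data are not simple, so Theorem A complements [KS, CHV] and does not contain them.

### 1.4 Method

The proof of Theorem B follows the scheme of [BBBCF], which rests on Ball's convolution argument.

For Theorem A that scheme would lose a fixed factor at every scale, so we study extremisers instead. Weak limits of extremising sequences satisfy an exact inequality, (4.3) below. At their largest scale, this forces them to be nearly Gaussian. We then carry a pointwise Gaussian bound down through all smaller scales. Errors do not accumulate, because averaging along the fibres of the $B_j$ contracts them. This contraction comes from simplicity.

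### 1.5 Results used

**(F1)** [LCCV, CL] $\mathrm{BL}(L)$ is the supremum of the ratios of admissible tuples of centred Gaussians.

**(F2)** [CL, §1.1] Let $L$ be simple. Then $\mathrm{BL}(L)<\infty$. Moreover, there are positive definite $V_i$, and a positive semidefinite $\Pi$ on $E$ with diagonal blocks $V_i^{-1}$, such that the inverses $U_j=(L_j\Pi L_j^*)^{-1}$ exist and
$$\sum d_jL_j^*U_jL_j\le\bigoplus c_iV_i .$$
The Gaussians $e^{-\pi\langle V_iy,y\rangle}$, $e^{-\pi\langle U_jy,y\rangle}$ have ratio $\mathrm{BL}(L)$.

**(F3)** [Mi] A function of one variable that is definable in the real field with the power functions $x^a$, $a\in\mathbb R$, is either eventually zero or asymptotic at $+\infty$ to $bx^a$ for some $a$ and some $b\ne0$.

**(F4)** [N] Let $X,X'$ be jointly Gaussian standard vectors whose cross-covariance has norm $\rho<1$. Then $\mathbb P(X\in A,\ X'\in A)\le\mathbb P(X\in A)^{2/(1+\rho)}$.

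We write $\gamma_s$ for the centred Gaussian density, or measure, with covariance $s\cdot\mathrm{id}$ on any Euclidean space. We put $\gamma=\gamma_1$. The letter $K$ denotes constants that depend only on the datum and may change from line to line.

## 2. Preliminaries

The constant $C(B,\Omega)$ increases with $\Omega$, and $C(B,E)=\sup_RC(B,Q(0,R))$. It is unchanged by the substitution
$$B\mapsto r^{-1}\big(B(z+r\,\cdot)-B(z)\big),\qquad\Omega\mapsto r^{-1}(\Omega-z),\tag{2.1}$$
which also preserves $\mathrm{Lip}(B_j-L_j)$. In particular $C(L,Q(0,1))=\mathrm{BL}(L)$.

Call a tuple *$\eta$-admissible* if (1.1) holds with $B_jx+v_j$ in place of $B_jx$, for all $|v_j|\le\eta$. Let $C_\eta(B,\Omega)$ be the best constant for such tuples.

**Lemma 2.1.** *If $\Omega$ is a compact box, then $C(B,\Omega)=\sup_{\eta>0}C_\eta(B,\Omega)$. Moreover $C(\cdot,\Omega)$ is lower semicontinuous under uniform convergence.*

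*Proof.* Let $f$ be admissible. By the Vitali–Carathéodory theorem, choose bounded upper semicontinuous functions $0\le f_i'\le f_i$ and lower semicontinuous functions $f_j'>f_j$, with integrals as close as we like to the original ones. Then (1.1) is strict for $f'$. Each $f_j'$ has a positive lower bound on $B_j(\Omega)$, so we may truncate the $f'_j$ at a large height and keep strictness.

The set of $(x,v)$ for which the shifted inequality is strict is open and contains $\Omega\times\{0\}$. By compactness, $f'$ is $\eta$-admissible for some $\eta>0$. This proves the first claim. The second follows because $C(B',\Omega)\ge C_\eta(B,\Omega)$ whenever $\max_j\sup_\Omega|B'_j-B_j|\le\eta$. ∎

Together with (2.1), Lemma 2.1 gives the lower bounds in Theorems A and B and in Corollary 1. Only the upper bounds remain.

For $g=(g_l)\in\prod GL(E_l)$ put
$$\chi(g)=\prod_j|\det g_j|^{d_j}\prod_i|\det g_i|^{-c_i}.$$
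This is the ratio of the Gaussian tuple $e^{-\pi|g_ly|^2}$. The next result extends the effective Lieb theorem of [BBBCF] to forward–reverse data. The reduction to diagonal matrices in its proof follows [BBCF, BBBCF].

**Proposition 2.2.** *There is $\sigma\in(0,1]$, depending only on the dimensions and exponents, such that every $L^0$ with $\mathrm{BL}(L^0)<\infty$ has a neighbourhood on which the following hold.*

1. *$\mathrm{BL}$ is finite and Hölder continuous with exponent $\sigma/3$.*
2. *For each $L$ and each $R\ge1$, there is an admissible Gaussian tuple with $\|g_l^{\pm1}\|\le KR$ and $\chi(g)\ge(1-KR^{-\sigma})\mathrm{BL}(L)$.*

*Proof.* For linear $M:E\to\bigoplus E_j$ put $g\cdot M=(\bigoplus g_j)M(\bigoplus g_i)^{-1}$, and define
$$\mathcal A(M)=\inf_{\chi(g)=1}\|g\cdot M\|,$$
where the norm is the operator norm. Let $\tilde L=(\sqrt{d_j}L_j)_j\circ\bigoplus c_i^{-1/2}\mathrm{id}$. The tuple $e^{-\pi|g_ly|^2}$ is admissible exactly when $\|g\cdot\tilde L\|\le1$. Multiplying all the $g_j$ by a common scalar and using (F1), we get
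$$\mathrm{BL}(L)=\mathcal A(\tilde L)^{-D}.$$

*The function $\mathcal A$ is continuous.* As an infimum of continuous functions it is upper semicontinuous. For lower semicontinuity, suppose that $M^k\to M$, $\chi(g^k)=1$ and $g^k\cdot M^k\to P$. It suffices to show that $\mathcal A(M)\le\|P\|$.

By the singular value decomposition and compactness of the orthogonal groups, we may assume $g^k=e^{t_k}$. Here $t_k$ lies in the vector space $\mathfrak a$ of real diagonal tuples $t$ with $\chi(e^t)=1$. The element $e^t$ multiplies the matrix entry with index $a$ by $e^{w_a(t)}$, where $w_a$ is a linear form on $\mathfrak a$.

Let $A=\{a:M_a\ne0\}$ and $\mathcal C=\{t:w_a(t)\le0\text{ for all }a\in A\}$. Let $S$ be the set of $a\in A$ for which $w_a$ vanishes on $\mathcal C$. Choose $\tau\in\mathcal C$ with $w_a(\tau)<0$ for all $a\in A\setminus S$.

For $a\in A$, the sequence $w_a(t_k)$ is bounded above. For $a\in S$, Farkas' lemma writes $-w_a$ as a nonnegative combination of the forms indexed by $A$, so $w_a(t_k)$ is bounded. Along a subsequence, therefore, $w_a(t_k)\to w_a(t)$ for all $a\in S$ and a single $t\in\mathfrak a$.

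Obtain $P'$ from $P$ by keeping the entries with $w_a\in\mathrm{span}\{w_b:b\in S\}$ and setting the others to zero. A kept entry equals $e^{w_a(t)}M_a$ and has $w_a(\tau)=0$. Hence $P'=\lim_{s\to\infty}e^{t+s\tau}\cdot M$, and so $\mathcal A(M)\le\|P'\|$.

On the other hand, $P'$ is the mean value of $e^{\sqrt{-1}\,u}\cdot P$ as $u$ runs over the common kernel of the $w_b$, $b\in S$. All these matrices have norm $\|P\|$. So $\|P'\|\le\|P\|$, which proves continuity.

*The rate.* Define $\mathcal A_R$ like $\mathcal A$, with the extra constraint $\|g_l^{\pm1}\|\le R$. It is $R^2$-Lipschitz and decreases to $\mathcal A$ as $R\to\infty$. By Dini's theorem,
$$e(R)=\max_{\|M\|\le1}\big(\mathcal A_R(M)-\mathcal A(M)\big)\to0 .$$
The function $e$ is definable as in (F3). Hence $e(R)\le KR^{-\sigma}$ for some $\sigma\in(0,1]$. Optimising in $R$ shows that $\mathcal A$ is locally Hölder with exponent $\sigma/(2+\sigma)$, which gives (1). For (2), take a minimiser $g$ for $\mathcal A_R(\tilde L)$ and divide the $g_j$ by $\mathcal A_R(\tilde L)$. ∎

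## 3. Proof of Theorem B

Take $\beta=\sigma/8$. Let $x$ be near $x_0$ and let $r$ be small. Put $L=dB(x)$, and let $A$ be the affine Taylor polynomial of $B$ at $x$. Replacing $\omega(t)$ by $K\omega(Kt)+t$, we may assume that $w:=\omega(r)>0$ and that $|B_j-A_j|\le rw$ on $Q(x,r)$.

Fix $\eta>0$. If $rw\le\eta$, then every $\eta$-admissible tuple is admissible for $A$. Hence
$$C_\eta(B,Q(x,r))\le\mathrm{BL}(dB(x)).\tag{3.1}$$
If $rw>\eta$, we claim that
$$C_\eta(B,Q(x,r))\le(1+Kw^\beta)\,C',\qquad C':=\sup_{z\in Q(x,2r)}C_\eta(B,Q(z,r/2)).\tag{3.2}$$

Take $g$ from Proposition 2.2 with $R=w^{-1/8}$, and put $\rho=rw^{1/2}$. Define the even functions
$$\varphi_i(y)=e^{-\pi|g_iy/\rho|^2}\mathbf 1_{|y|\le r/2},\qquad\varphi_j(y)=\sup_{|y'-y|\le2rw}e^{-\pi|g_jy'/\rho|^2}.$$
In the variable $g_ly/\rho$, the cutoff removes only points of norm at least $w^{-3/8}/K$, and the supremum moves points by at most $Kw^{3/8}$. So the ratio of $(\varphi_l)$ is at least $(1-Kw^\beta)\mathrm{BL}(L)$.

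Let $f$ be $\eta$-admissible on $Q(x,r)$, with each $f_i$ vanishing outside the corresponding ball. For $x'\in Q(x,r)$, $z\in E$ and $|v_j|\le\eta$ we have
$$|B_jx'+v_j-A_jz-L_j(x'-z)|\le2rw .$$
So for $z\in Q(x,2r)$, the tuple $f_i\,\varphi_i(\cdot-z_i)$, $f_j\,\varphi_j(\cdot-A_jz)$ is $\eta$-admissible on $Q(z,r/2)$. This gives
$$\prod_i(f_i*\varphi_i)(z_i)^{c_i}\le C'\prod_j(f_j*\varphi_j)(A_jz)^{d_j}.$$
For all other $z$ the left side vanishes. We may thus apply the linear inequality to the convolutions. It shows that the ratio of $f$ times the ratio of $\varphi$ is at most $C'\,\mathrm{BL}(L)$. This proves (3.2).

Start at $x_0$ and iterate (3.2) until (3.1) applies. The centres stay in $Q(x_0,4r)$. Letting $\eta\to0$ and using Lemma 2.1, we obtain
$$C(B,Q(x_0,r))\le\exp\Big(K\sum_{k\ge0}\omega(2^{-k}r)^\beta\Big)\sup_{x\in Q(x_0,4r)}\mathrm{BL}(dB(x)).$$
Proposition 2.2(1) completes the proof. ∎

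## 4. Extremal measures

We begin the proof of Theorem A. If $n=1$, it follows from Hölder's inequality and a change of variables. Assume from now on that $n\ge2$.

### 4.1 Normalisation

Write $L_i=B_i:E\to E_i$ for the coordinate projections. We first arrange that there is an index $0$ with $E_0=E$ and $L_0=\mathrm{id}$.

If $|I|=1$, write $I=\{0\}$. Scaling all exponents only raises the constants to a common power, so we may assume $c_0=1$.

If $|I|\ge2$, add to $J$ an index $0$ with $B_0=L_0=\mathrm{id}$ and $d_0=\eta$, and replace each $c_i$ by $c_i+\eta$. The new datum is still simple. The constant $C(B,E)$ does not decrease, as one sees by taking $f_0=\bigotimes f_i$. An admissible Gaussian tuple for the new datum satisfies
$$\eta U_0+\sum_{j\ne0}d_jL_j^*U_jL_j\le\bigoplus(c_i+\eta)V_i .$$
So $((1+\eta/c_i)V_i,U_j)$ is admissible for the old datum, and $U_0\le\bigoplus(1+c_i/\eta)V_i$. By (F1), the new linear constant is at most
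$$\mathrm{BL}(L)\prod_i(1+\eta/c_i)^{c_in_i/2}(1+c_i/\eta)^{\eta n_i/2}.$$
This tends to $\mathrm{BL}(L)$ as $\eta\to0$. It therefore suffices to treat the new datum for each fixed $\eta$.

In both cases the matrix $\Pi$ of (F2) is now invertible. Give $E,E_i,E_j$ the inner products defined by $\Pi^{-1},V_i,U_j$. The $E_i$ need no longer be orthogonal in $E$. Each $L_l$ then satisfies $L_lL_l^*=\mathrm{id}$, so $P_l=L_l^*L_l$ is an orthogonal projection. The two sides of the inequality in (F2) now have the same trace $D$, so they are equal.

Renormalising the Lebesgue measures multiplies $C(B,E)$ and $\mathrm{BL}(L)$ by the same factor. We may thus assume
$$\sum_ic_iP_i=\sum_jd_jP_j,\qquad\mathrm{BL}(L)=1.\tag{4.1}$$

Suppose the upper bound in Theorem A fails. By mollification and Lemma 2.1, there are smooth maps $B^m$, positive numbers $\varepsilon_m\to0$ and boxes $\Omega^m=Q(0,R_m)$ with
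$$\mathrm{Lip}(B_j^m-L_j)\le\varepsilon_m,\qquad C_m:=C(B^m,\Omega^m)\to C_\infty\in(1,\infty].$$
We will show that $C_\infty\le1$. We pass to subsequences freely, take $m$ large, and often omit the index $m$.

By Proposition 2.2, $\Lambda_m:=\sup_x\mathrm{BL}(dB^m(x))\to1$. For fixed $m$, Theorem B and compactness give
$$\limsup_{r\to0}\ \sup_{z\in\mathcal K}C(B^m,Q(z,r))\le\Lambda_m\quad\text{for every compact }\mathcal K\subset E.\tag{4.2}$$
In particular $C_m<\infty$. To see this, cut each $\Omega_i$ into finitely many small pieces and restrict each $f_i$ to its heaviest piece.

### 4.2 An exact inequality

For fixed $m$, take admissible tuples whose ratios tend to $C_m$, with $f_i$ supported in $\Omega_i$ and $f_j$ in $B_j(\Omega)$. Along a subsequence, $f_l/\int f_l$ converges weakly to a compactly supported probability measure $\nu_l=\nu_l^m$.

Let $(h_l)$ be a bounded tuple that is admissible on $E$. Suppose the $h_i$ are lower semicontinuous and the $h_j$ are upper semicontinuous. The products $f_lh_l$ form an admissible tuple. Applying (1.2) to it and passing to the limit gives
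$$\prod_i\Big(\int h_i\,d\nu_i\Big)^{c_i}\le\prod_j\Big(\int h_j\,d\nu_j\Big)^{d_j}.\tag{4.3}$$
If each $h_i$ vanishes outside the ball $|y-z_i|\le r$, the same argument gives
$$C_m\prod_i\Big(\int h_i\,d\nu_i\Big)^{c_i}\le C(B,Q(z,r))\prod_j\Big(\int h_j\,d\nu_j\Big)^{d_j}.\tag{4.4}$$

Suppose all the $\nu_i$ are point masses. Take the $h_i$ to be indicators of small open balls about these points, and take $h_j=1$. Then (4.4) and (4.2) give $C_m\le\Lambda_m$. So for large $m$, the $\nu_i$ are not all point masses.

**Lemma 4.1.** *After substitutions (2.1), with the measures moved accordingly, we have $B^m(0)=0$ and*
$$\nu_l^m(|y|\ge R)\le K_qR^{-q}\qquad\text{for all }q,R>0,\tag{4.5}$$
*with $K_q$ independent of $m$. Moreover, no subsequential limit of $(\nu_i^m)_{i\in I}$ consists only of point masses.*

*Proof.* Make any substitution (2.1), so that $B(0)=0$, and put $t(R)=\max_i\nu_i(|y|\ge R)$. Choose $K_0$ with $|B_jx|\le K_0\max_i|x_i|$. Applying (4.3) with $h_i=\mathbf 1_{|y|<R}$ and $h_j=\mathbf 1_{|y|\le K_0R}$ gives
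$$\nu_j(|y|>K_0R)\le Kt(R).\tag{4.6}$$

A line in $E_i$ is a proper product subspace of $E$. By simplicity and compactness of the unit sphere, there are $a,b>0$ such that
$$\sum_{j:\,|L_je|\ge a|e|}d_j\ge(1+b)c_i\qquad(0\ne e\in E_i).$$
Fix $i$, and suppose $t(R)<\tau\le1/2$. Put
$$h_i=\tau^{-1-b}\mathbf 1_{|y|>MR/2},\qquad h_{i'}=\mathbf 1_{|y|<R}\ \ (i'\ne i),\qquad h_j=1+\tau^{-1}\mathbf 1_{|y|\ge2K_0R}.$$
This tuple is admissible if $M$ is a large constant and $\varepsilon$ is small. Indeed, where the left side of (1.1) is nonzero, every $j$ with $|L_jx_i|\ge a|x_i|$ satisfies
$$|B_jx|\ge a|x_i|/2-KR\ge2K_0R.$$
By (4.3) and (4.6), $\nu_i(|y|\ge MR)\le K\tau^{1+b}$. Hence $t(MR)\le Kt(R)^{1+b}$ whenever $t(R)<1/2$.

It follows that there is a constant $t_0\in(0,1/2)$ such that $t(R)\le t_0$ implies $t(M^kR)\le t_0^{(1+b/2)^k}$ for all $k\geq 0$. In that case $t(\rho R)\le K_q\rho^{-q}$ for all $\rho,q>0$.

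Let $r^*$ be the infimum of the $R$ for which some $z\in E$ satisfies $\max_i\nu_i(|y-z_i|\ge R)\le t_0$. For any such $R$, each $\nu_i$ has variance at most $KR^2$. So $r^*>0$. Choose such a pair $(z,R)$ with $R<2r^*$, and use (2.1) to make $z=0$ and $R=1$. Together with (4.6), this gives (4.5).

After this substitution $r^*>1/2$. So every $z$ satisfies $\max_i\nu_i(|y-z_i|\ge1/2)>t_0$, which gives the last claim. ∎

By (4.1), we have $\sum d_j|B_jx-B_jz|^2\le\lambda_0\sum c_i|x_i-z_i|^2$ with $\lambda_0=1+K\varepsilon$. Hence
$$\prod_i\gamma_s(x_i-z_i)^{c_i}\le\lambda_0^{D/2}\prod_j\gamma_{\lambda_0s}(B_jx-B_jz)^{d_j}.\tag{4.7}$$
Now (4.3) yields, for all $z\in E$ and $s>0$,
$$\prod_i(\nu_i*\gamma_s)(z_i)^{c_i}\le\lambda_0^{D/2}\prod_j(\nu_j*\gamma_{\lambda_0s})(B_jz)^{d_j}.\tag{4.8}$$

**Lemma 4.2.** *After passing to a subsequence and making one further substitution (2.1), independent of $m$, we have $\nu_l^m\to\gamma$ weakly for every $l$.*

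*Proof.* We adapt the heat flow computation of [CLL, BCCT]. By (4.5) we may assume that $\nu_l^m\to\nu_l^\infty$ weakly. Put $u_l(\cdot,s)=\nu_l^\infty*\gamma_s$. Letting $m\to\infty$ in (4.8) shows that these positive smooth probability densities are admissible for $L$.

Equality holds everywhere in (1.1). Otherwise we could raise $u_0$ (if $0\in I$) or lower it (if $0\in J$) on an open set, and contradict $\mathrm{BL}(L)=1$. With $q_i=c_i$ and $q_j=-d_j$, we therefore have
$$\sum_lq_l\log u_l(L_lz,s)=0.$$
Put $v_l=(\nabla\log u_l)(L_lz,s)$. Applying $\nabla$ and $\partial_s-\frac12\Delta$ to this identity gives
$$\sum q_lL_l^*v_l=0,\qquad\sum q_l|v_l|^2=0.$$
Define $w\in E$ by $L_iw=v_i$ for all $i$. Since $\sum q_lP_l=0$, we get $\sum q_l|v_l-L_lw|^2=0$. The terms with $l\in I$ vanish and the others have the same sign. So $v_l=L_lw$ for every $l$, and $w=v_0$.

Let $H_l$ be the Hessian of $\log u_l$ at $L_lz$. Differentiating $v_l=L_lv_0$ gives $L_lH_0=H_lL_l$. Taking $l\in I$ shows that $H_0$ is block diagonal, so each eigenspace $T$ of $H_0$ is a product subspace. Also $P_lH_0=L_l^*H_lL_l$ is symmetric, so $P_l$ commutes with $H_0$ and preserves $T$. Taking the trace of (4.1) on $T$ gives
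$$\sum c_i\dim T_i=\sum d_j\dim L_jT .$$
By simplicity, $T=E$.

Thus the Hessian of $\log u_0$ is scalar at every point. As $n\ge2$, it is constant. So $u_0$ is an isotropic Gaussian, and $v_l=L_lv_0$ shows that $u_l$ is its image under $L_l$. Taking Fourier transforms, we find $z\in E$ and $s_0\ge0$ such that each $\nu_l^\infty$ is Gaussian with mean $L_lz$ and covariance $s_0\cdot\mathrm{id}$. By Lemma 4.1, $s_0>0$. Apply (2.1) with this $z$ and $r=\sqrt{s_0}$. The bounds (4.5) persist. ∎

## 5. Theorem A in the forward case

In this section $I=\{0\}$, $c_0=1$ and $\sum d_jP_j=\mathrm{id}$. Write $\mu=\nu_0$ and $F_s=\mu*\gamma_s$.

Fix $j$ and a bounded continuous function $\psi$. Apply (4.3) with $h_j=1+t\psi$, $h_0=(h_j\circ B_j)^{d_j}$, and all other functions equal to $1$. Differentiating at $t=0$ shows that $\nu_j$ is the image of $\mu$ under $B_j$.

We use two consequences of simplicity.

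**(S1)** There is $\kappa<1$ such that, for small $\varepsilon$ and all $x$,
$$\sum d_j|B_jx|^4\le\kappa\Big(\sum d_j|B_jx|^2\Big)^2.$$
Indeed, a unit vector $x$ satisfies $\sum d_j|L_jx|^4\le\sum d_j|L_jx|^2=1$. Equality would force $|L_jx|\in\{0,1\}$ for all $j$, and then the line $\mathbb Rx$ would violate simplicity. Now use compactness and $|B_jx-L_jx|\le\varepsilon|x|$.

**(S2)** Call $S\subset J$ *spanning* if $\sum_{j\in S}\ker L_j=E$. There is $\theta<1$ such that $\sum_{j\in S}d_j\le\theta$ for every non-spanning $S$. Indeed, if a hyperplane $T$ contains these kernels, then
$$n-1<\sum_j d_j\dim L_jT\le n-\sum_{j\in S}d_j.$$

### 5.1 A recursion between scales

The map $x\mapsto L_j^*B_jx+(\mathrm{id}-P_j)x$ fixes $0$ and differs from the identity by an $\varepsilon$-Lipschitz map. Let $\Phi_j$ be its inverse. The image under $B_j$ of a density $F$ has density
$$\mathcal R_jF(y)=\int_{\ker L_j}\big((F\circ\Phi_j)\det d\Phi_j\big)(L_j^*y+\xi)\,d\xi .$$
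Since $\Phi_j$ is $(1-\varepsilon)^{-1}$-Lipschitz and $\det d\Phi_j=1+O(\varepsilon)$, we have
$$\gamma_s(y-B_jx)\le(1+K\varepsilon)\,\mathcal R_j\big[\gamma_{s/(1-\varepsilon)^2}(\cdot-x)\big](y).$$
Integrate this against $d\mu(x)$ and use (4.8). With $\lambda=\lambda_0(1-\varepsilon)^{-2}>1$, we obtain
$$F_s\le\lambda_0^{n/2}\prod_j\big((\nu_j*\gamma_{\lambda_0s})\circ B_j\big)^{d_j}\le\mathcal TF_{\lambda s},\tag{5.1}$$
where
$$\mathcal TF:=(1+K\varepsilon)\prod_j\big((\mathcal R_jF)\circ B_j\big)^{d_j}.$$
The operator $\mathcal T$ is monotone, and $\lambda\to1$ as $m\to\infty$.

### 5.2 A barrier

For small $\delta>0$ put
$$\ell_\delta(t)=\frac{\log(1+\delta t)}{\delta}=\int_0^t\frac{dv}{1+\delta v},\qquad b_\delta(x)=(2\pi)^{-n/2}\exp\big(\delta-\ell_\delta(|x|^2/2)\big).$$
Then
$$e^\delta\gamma\le b_\delta\le e^{\delta(1+|x|^4)}\gamma,\qquad b_\delta\le K(1+|x|)^{-n-8}.\tag{5.2}$$
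For $k\le n$ and $t\ge0$, the beta integral gives
$$(2\pi)^{-k/2}\int_{\mathbb R^k}e^{-\ell_\delta(t+|\xi|^2/2)}\,d\xi=(1+O(\delta))\,e^{-(1-k\delta/2)\ell_\delta(t)}.\tag{5.3}$$
In particular $\int b_\delta=1+O(\delta)$.

**Lemma 5.1.** *Fix $\kappa'\in(\kappa,1)$. There are constants $K$ and $R_0$ such that, for small $\delta$ and $\varepsilon\le\delta^2$,*
$$\mathcal Tb_\delta\le e^{K\delta}b_{\kappa'\delta}\ \text{ everywhere},\qquad\mathcal Tb_\delta\le b_\delta\ \text{ on }\{|x|\ge R_0\}.$$

*Proof.* Multiplying $t$ by $1+O(\varepsilon)$ changes $\ell_\delta(t)$ by $O(\varepsilon/\delta)=O(\delta)$. So (5.3) gives
$$\mathcal R_jb_\delta(y)\le(2\pi)^{-n_j/2}\exp\big(K\delta-(1-n\delta)\ell_\delta(|y|^2/2)\big).$$
For $x\ne0$ put $t=\frac12\sum d_j|B_jx|^2=(1+O(\varepsilon))|x|^2/2$ and $a_j=|B_jx|^2/(2t)$. Then $\sum d_ja_j=1$, and $\sum d_ja_j^2\le\kappa$ by (S1). The function $a\mapsto\ell_{\delta a}(t)$ is convex and decreasing. By Jensen's inequality,
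$$\sum d_j\ell_\delta(a_jt)=\sum d_ja_j\,\ell_{\delta a_j}(t)\ge\ell_{\kappa\delta}(t).$$
The derivative of $(1-n\delta)\ell_{\kappa\delta}-\ell_{\kappa'\delta}$ is at least $-n\delta$ everywhere, and it is nonnegative for $t\ge K$. So this function is at least $-K\delta$. This proves the first claim.

The function $\ell_{\kappa'\delta}-\ell_\delta$ is increasing, and it is at least $(1-\kappa')\delta t^2/8$ for $t\le1/\delta$. The second claim follows. ∎

### 5.3 Averaging along fibres

Let $\mathcal E_j$ be conditional expectation given $B_j$, with respect to $\gamma$:
$$\mathcal E_jW(x)=\frac{\mathcal R_j(W\gamma)(B_jx)}{\mathcal R_j\gamma(B_jx)} .$$
For a word $\mathbf j=(j_1,\dots,j_N)$ put $\mathcal E_{\mathbf j}=\mathcal E_{j_1}\cdots\mathcal E_{j_N}$. This is a Markov operator that preserves $\gamma$.

Let $\mathcal E^0_{\mathbf j}$ be the same operator for the linear maps $L_j$. Its kernel at $x$ is Gaussian with mean $\Theta x$ and covariance $\mathrm{id}-\Theta\Theta^*$, where $\Theta=P_{j_N}\cdots P_{j_1}$.

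Call a word *spanning* if its set of letters is spanning. For such a word $\|\Theta\|<1$, because $|\Theta x|=|x|$ forces $x\perp\ker L_j$ for every letter $j$.

**Lemma 5.2.** *Fix a word, and let $x^m\to x$. As $m\to\infty$, the kernel of $\mathcal E_{\mathbf j}$ at $x^m$ converges weakly to the kernel of $\mathcal E^0_{\mathbf j}$ at $x$. For a spanning word the kernels converge in total variation, locally uniformly in the starting point.*

*Proof.* The kernel is the law of $X_N$, where
$$X_0=x^m,\qquad X_q=\Phi_{j_q}(L_{j_q}^*B_{j_q}X_{q-1}+\xi_q),\qquad \xi_q\in\ker L_{j_q}.$$
The conditional density of $\xi_q$ is read off from the formula for $\mathcal R_{j_q}$. The joint density of $\xi=(\xi_1,\dots,\xi_N)$ converges pointwise to the standard Gaussian density. By Scheffé's lemma it converges in $L^1$.

We have $X_N=\Xi^m(\xi)$, where the smooth maps $\Xi^m$ converge pointwise to an affine map $\Xi$, and $\mathrm{Lip}(\Xi^m-\Xi)\to0$. This gives weak convergence.

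For a spanning word the limit law is nondegenerate, so $\Xi$ is onto. Choose a linear map $\Xi'$ such that $(\Xi,\Xi')$ is bijective. For large $m$, the maps $(\Xi^m,\Xi')$ are diffeomorphisms, and their inverses converge in $C^1_{\rm loc}$. By the change of variables formula and Scheffé's lemma, their images of the Gaussian measure converge in total variation. So do the first marginals. The limit kernel is continuous in $x$ in total variation, so the convergence is locally uniform. ∎

**Convention.** We now fix a small $\delta$ first and then let $m\to\infty$. Constants $K$ do not depend on $\delta$, $m$ or $s$. We write $X=o(\delta)$ if
$$\lim_{\delta\to0}\ \limsup_{m\to\infty}\ \sup\ |X|/\delta=0 .$$
The supremum is over the scales, sets or points under consideration. Words and the auxiliary parameters $\eta,N,R$ are held fixed. The norm $\|\cdot\|_1$ is that of $L^1(\gamma)$.

**Lemma 5.3.** *Let $S$ be spanning and let $K'$ be fixed. For $j\in S$, let $A_j$ be a Borel union of fibres of $B_j$ with $\gamma(A_j)\le K'\delta$. Then $\gamma(\bigcap_{j\in S}A_j)=o(\delta)$.*

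*Proof.* We use Christ's method of refinements [Ch]. Let $A=\bigcap A_j$, and suppose $\gamma(A)\ge\eta\delta$ for a fixed $\eta>0$. Write $S=\{j_1,\dots,j_N\}$ and $\eta'=\eta/(2NK')$. Put $A^0=A$ and
$$A^q=\{x\in A^{q-1}:\mathcal E_{j_q}\mathbf 1_{A^{q-1}}(x)\ge\eta'\}.$$
Then $\gamma(A^{q-1}\setminus A^q)\le\eta'\gamma(A_{j_q})$, so $\gamma(A^N)\ge\eta\delta/2$. For the word $\mathbf j=(j_N,\dots,j_1)$ we have $\mathcal E_{\mathbf j}\mathbf 1_A\ge\eta'^N$ on $A^N$. Hence
$$\int_A\mathcal E_{\mathbf j}\mathbf 1_A\,d\gamma\ge\eta'^N\eta\delta/2 .$$
By Lemma 5.2 and (F4), the left side is at most $(K'\delta)^{2/(1+\|\Theta\|)}+o(\delta)=o(\delta)$. This is a contradiction for small $\delta$ and large $m$. ∎

### 5.4 The bound at all scales

**Proposition 5.4.** *For every small $\delta$ and all sufficiently large $m$, we have $F_s\le b_\delta$ for every $s\in(0,2\delta^2]$.*

*Proof.* Call $s\in(0,2\delta^2]$ *good* if $F_{s'}\le b_\delta$ for all $s'\in[s,2\delta^2]$.

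**Step 0: the scale $\delta^2$ is good.** Let $s\in[\delta^2,2\delta^2]$. Then $\ell_\delta(t)-t/(1+s)\le s^2/\delta\le4\delta^3$ for all $t\ge0$. Hence $\gamma_{1+s}\le e^{-\delta/2}b_\delta$. By Lemma 4.2, $F_s\to\gamma_{1+s}$ uniformly in $x$ and in these $s$. By (4.5), $F_s\le K_\delta(1+|x|)^{-1-2/\delta}$, which decays faster than $b_\delta$. So $F_s\le b_\delta$ for large $m$.

For the remaining steps put
$$w_s=F_s/\gamma-1,\qquad v_s=\min(w_s^+,1),\qquad\varpi(x)=1+|x|^4,\qquad\mathcal M=\sum_jd_j\mathcal E_j .$$
Let $s$ be good and let $\eta\in(0,1]$ be fixed. By (5.2), $w_s>\eta$ only where $\varpi\ge\eta/(K\delta)$. Using (5.2) and $\int w_s\,d\gamma=0$, we get
$$v_s\le K\delta\varpi,\qquad\|(w_s-\eta)^+\|_1=o(\delta),\qquad\|w_s\|_1=2\|w_s^+\|_1\le K\delta.\tag{5.4}$$

The recursion (5.1) can be written
$$1+w_s\le\zeta\prod_j(1+a_j)^{d_j},\qquad a_j:=\mathcal E_jw_{\lambda s}\ge-1.\tag{5.5}$$
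Here $\zeta=\mathcal T\gamma/\gamma$ tends to $1$ locally uniformly as $m\to\infty$.

Finally, $\mathcal M^N=\sum_{\mathbf j}d_{j_1}\cdots d_{j_N}\,\mathcal E_{\mathbf j}$. By (S2),
$$\sum_{\mathbf j\text{ not spanning}}d_{j_1}\cdots d_{j_N}\le2^{|J|}\theta^N.\tag{5.6}$$

**Step 1: if $s$ and $\lambda s$ are good, then $\|(w_s-\mathcal Mw_{\lambda s})^+\|_1=o(\delta)$.**

Fix $\eta\in(0,1/2)$. By (5.4) and Jensen's inequality, $\|a_j\|_1\le K\delta$ and $\|(a_j-1/2)^+\|_1=o(\delta)$. Let $Z$ be the set of $x$ at which at least one of the following holds:

- $|x|>1/\delta$;
- $a_j(x)>1$ for some $j$;
- the set $S(x)=\{j:|a_j(x)|>\eta\}$ is spanning.

The set $\{|a_j|>\eta\}$ is a union of fibres of $B_j$ and has measure at most $K\delta/\eta$. So Lemma 5.3 gives $\gamma(Z)=o(\delta)$. Since $|u|\le1+(u-1)^+$ for $u\ge-1$, it follows that
$$\int_Z\Big(|w_s|+\sum_j|a_j|\Big)d\gamma=o(\delta).$$

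Outside $Z$, all $|a_j|\le1$ and $\sum_{j\in S(x)}d_j<1$. The weighted AM–GM inequality gives
$$\prod_{j\in S(x)}(1+a_j)^{d_j}\le1+\sum_{j\in S(x)}d_ja_j .$$
The remaining factors have $|a_j|\le\eta$, and we expand them by Taylor's formula. By (5.5), outside $Z$,
$$w_s\le\sum_jd_ja_j+K\eta\sum_j|a_j|+o(\delta).$$
Thus $\|(w_s-\mathcal Mw_{\lambda s})^+\|_1\le K\eta\delta+o(\delta)$. As $\eta$ is arbitrary, Step 1 follows.

**Step 2: if $s\le\frac32\delta^2$ is good, then $\|w_s\|_1=o(\delta)$.**

Fix $N$ and put $s'=\lambda^Ns$. For large $m$, all the scales $s,\lambda s,\dots,s'$ are good. The operator $\mathcal M$ is positive and bounded on $L^1(\gamma)$. Iterating Step 1 therefore gives
$$\|w_s^+\|_1\le\|\mathcal M^Nw_{s'}\|_1+o(\delta).$$

Let $\mathbf j$ be spanning. The function $\min(w_{s'},1)$ is bounded by $1$ in absolute value and differs from $w_{s'}$ by $o(\delta)$ in $L^1(\gamma)$. By Lemma 5.2,
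$$\|\mathcal E_{\mathbf j}w_{s'}-\mathcal E^0_{\mathbf j}w_{s'}\|_1=o(\delta).$$
The function $\gamma\,\mathcal E^0_{\mathbf j}(1+w_{s'})$ is the density of $\Theta^*X+(\mathrm{id}-\Theta^*\Theta)^{1/2}G$, where $X$ and $G$ are independent with densities $F_{s'}$ and $\gamma$. Recall that $\mu\to\gamma$ weakly and that $\|\Theta\|<1$. So this density converges in $L^1(dx)$, uniformly in $s'$, to the Gaussian density with covariance $\mathrm{id}+s'\Theta^*\Theta$. That density is within $O(\delta^2)$ of $\gamma$ in $L^1(dx)$. Hence $\|\mathcal E_{\mathbf j}w_{s'}\|_1=o(\delta)$.

For the other words we use (5.4) and (5.6). Altogether $\|w_s\|_1=2\|w_s^+\|_1\le K\theta^N\delta+o(\delta)$. As $N$ is arbitrary, Step 2 follows.

**Step 3: if $s\le\delta^2$ and $\lambda s$ is good, then $F_s\le b_\delta$.**

For $|x|\ge R_0$ this follows from (5.1) and Lemma 5.1. By (5.2), it remains to show that $w_s\le\delta$ on $\{|x|\le R_0\}$.

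On any fixed ball we have $\mathcal E_jv_{\lambda s}=O(\delta)$, by (5.4). On the same ball $\mathcal E_j(w_{\lambda s}-1)^+=O(\delta^2)$, because
$$\gamma\,(w_{\lambda s}-1)^+\le K(1+|x|)^{-n-8}\,\mathbf 1_{\varpi\ge1/(K\delta)}.$$
So (5.5) gives
$$w_s^+\le\mathcal Mv_{\lambda s}+o(\delta)\quad\text{on every fixed ball}.\tag{5.7}$$
The same holds with $\lambda^qs$ in place of $s$, for each fixed $q\ge1$. Thus the errors
$$e_q=(v_{\lambda^qs}-\mathcal Mv_{\lambda^{q+1}s})^+$$
are $o(\delta)$ on every fixed ball. They are at most $\min(1,K\delta\varpi)$ everywhere. By the weak convergence in Lemma 5.2, for every word and every $R$,
$$\sup_{|x|\le R_0}\mathcal E_{\mathbf j}e_q\le K\delta\sup_{|x|\le R_0}\mathcal E^0_{\mathbf j}\big(\varpi\mathbf 1_{|\cdot|\ge R}\big)+o(\delta).$$
As $R$ is arbitrary, the left side is $o(\delta)$. We may therefore iterate (5.7). For each fixed $N$,
$$w_s^+\le\mathcal M^Nv+o(\delta)\quad\text{on }\{|x|\le R_0\},\qquad v:=v_{\lambda^Ns}.$$

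We estimate each word on this ball. Since $\|\Theta\|\le1$, we have $\mathcal E^0_{\mathbf j}\varpi\le K\varpi$, with $K$ independent of the word. By weak convergence again, every word satisfies
$$\mathcal E_{\mathbf j}v\le K(1+R_0^4)\delta+o(\delta).$$
For a spanning word, $\gamma\,\mathcal E^0_{\mathbf j}v$ is the convolution of a measure of mass $\|v\|_1$ with a fixed nondegenerate Gaussian. So Lemma 5.2 and Step 2 give
$$\mathcal E_{\mathbf j}v\le K_{\mathbf j}\|v\|_1+o(\delta)=o(\delta).$$
By (5.6), we conclude that
$$w_s^+\le K(1+R_0^4)\theta^N\delta+o(\delta)\quad\text{on }\{|x|\le R_0\}.$$
Choose $N$ so that the first term is at most $\delta/2$. Then $w_s\le\delta$ on the ball, for small $\delta$ and large $m$, uniformly in $s$. This proves Step 3.

By Steps 0 and 3 and induction, $\lambda^{-k}\delta^2$ is good for every $k\ge0$. Since $\lambda>1$, the proposition follows. ∎

### 5.5 Conclusion of the forward case

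Fix $\delta$ and $m$ as in Proposition 5.4. Apply (4.4) to the Gaussians of (4.7), with $h_0$ cut off to the open ball of radius $r$ about $z$. For small $s$, the second inequality in (5.1), Proposition 5.4 and Lemma 5.1 give
$$C_m\int_{|x-z|<r}\gamma_s(x-z)\,d\mu(x)\le C(B,Q(z,r))\,e^{K\delta}b_{\kappa'\delta}(z).$$
Integrate over $z$ in the $r$-neighbourhood of $\Omega^m$. Let $s\to0$ and then $r\to0$. By (4.2) and (5.3),
$$C_m\le(1+K\delta)\Lambda_m .$$
Letting $m\to\infty$ and then $\delta\to0$ gives $C_\infty\le1$, a contradiction. This proves Theorem A for $|I|=1$.

## 6. Theorem A in general

Let $|I|\ge2$, and keep the setting of Section 4. By Lemma 4.2 and a diagonal choice, there are probability densities $f_l^m\to\gamma$ weakly, and positive numbers $\tilde C_m\to C_\infty$, such that
$$\tilde C_m\prod_if_i^m(x_i)^{c_i}\le\prod_jf_j^m(B_j^mx)^{d_j}\qquad(x\in E).\tag{6.1}$$
We use the forward case to pass this pointwise inequality to the weak limit.

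Fix $0<\tau<1/D$. Consider the forward datum on $E$ formed by all the maps $L_l$, $l\in I\cup J$, with exponents
$$p_i=1-\tau c_i,\qquad p_j=\tau d_j .$$
These exponents are positive, and $\sum p_ln_l=n$. For a subspace $0\ne T\ne E$,
$$\sum_lp_l\dim L_lT=\sum_i\dim L_iT+\tau\Big(\sum_jd_j\dim L_jT-\sum_ic_i\dim L_iT\Big).$$
If $T$ is a product subspace, this exceeds $\dim T$ by the simplicity of $L$. Otherwise $\sum_i\dim L_iT\ge\dim T+1$, and the last term is at least $-\tau D>-1$. So this forward datum is simple.

Let $C'$ be its linear constant, and let $C_m'$ be the constant of the maps $(B^m_l)$ on $E$. By the forward case of Theorem A, $C'_m\to C'$.

By (F2), there are centred Gaussian probability densities $\varphi_l$ on $E_l$ and $\Gamma$ on $E$ with
$$\prod_l(\varphi_l\circ L_l)^{p_l}=C'\,\Gamma.$$
A subscript $s$ will mean that the covariance is multiplied by $s$. Since $B^m(0)=0$, there are numbers $\lambda_m\to1$ such that, as in (4.7),
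$$C'\,\Gamma_s(x)\le\lambda_m^{n/2}\prod_l\varphi_{l,\lambda_ms}(B_l^mx)^{p_l}.$$
From (6.1) we get
$$\tilde C_m^\tau\prod_if_i^m(x_i)\le\prod_lf_l^m(B_l^mx)^{p_l}.$$
Multiply these two inequalities and integrate over $E$:
$$\tilde C_m^\tau\,C'\int_E\Gamma_s(x)\prod_if_i^m(x_i)\,dx\le\lambda_m^{n/2}\,C_m'\prod_l\Big(\int f_l^m\varphi_{l,\lambda_ms}\Big)^{p_l}.$$
Let $m\to\infty$ and then $s\to0$. The constant $C'$ cancels, and we obtain
$$C_\infty^\tau\prod_i(2\pi)^{-n_i/2}\le\prod_l(2\pi)^{-p_ln_l/2}.$$
Both products equal $(2\pi)^{-n/2}$. So $C_\infty\le1$, and this contradiction completes the proof of Theorem A. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 1.* Put $L=dB(x_0)$. The Lipschitz constant of $B_j-L_j$ on $Q(x_0,r)$ tends to $0$ with $r$. Extend $B_j-L_j$ to $E$ by composing it with the nearest-point projection onto this convex set, and apply Theorem A. The lower bound was noted after Lemma 2.1. ∎

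*Proof of Corollary 2.* By Theorem A, choose $\varepsilon$ so that every $2\varepsilon$-Lipschitz perturbation of $L$ has constant at most $2\,\mathrm{BL}(L)$. Put $\phi_j=B_j-L_j$, and let $U$ be the unit ball of $E$. For $x_0,\dots,x_{N-1}\in A$ and $u\in U$, define
$$\tilde\phi_j\Big(\sum_{k<N}t^kx_k+t^Nu\Big)=\sum_{k<N}t^k\phi_j(x_k).$$
Take $t>0$ small, depending on $A$ but not on $N$. Comparing two sequences at the first index where they differ shows that the balls $\sum t^kx_k+t^NU$ are disjoint and that $\tilde\phi_j$ is $2\varepsilon$-Lipschitz on their union. Extend $\tilde\phi_j$ to $E$ by Kirszbraun's theorem.

Apply the inequality for the maps $L_j+\tilde\phi_j$ to the functions
$$\tilde f_j=\sum_{y_0,\dots,y_{N-1}\in B_j(A)}\Big(\prod_kf_j(y_k)\Big)\mathbf 1_{\sum t^ky_k+t^NL_jU}.$$
The powers of $t$ cancel, because $\sum d_jn_j=n$. This leaves
$$\Big(\sum_{x\in A}\prod_jf_j(B_jx)^{d_j}\Big)^N\le K\prod_j\Big(\sum_{y\in B_j(A)}f_j(y)\Big)^{d_jN}.$$
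Take $N$-th roots and let $N\to\infty$. ∎
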